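\documentclass[reqno,12pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{The 2-torsion in class groups via a gap principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of degree $n\geq5$ and absolute discriminant $D_K$. Bonolis showed that its class group has $O_{n,\eps}(D_K^{\frac12-\frac1{2n}-\delta_K+\eps})$ elements of order $2$, where $\delta_K\geq\frac1{28n}-\frac3{28n(n-1)}$. We give a short proof, with no sieve and no exponential sums, which allows $\delta_K=\frac1{10n}$. It rests on one inequality for the angle between two integral points of a hyperelliptic curve.
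\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field of degree $n$ and absolute discriminant $D_K$. Write $h(K)$ for its class number and $h_2(K)$ for the number of ideal classes whose square is trivial. One expects that $h_2(K)\ll_{n,\eps}D_K^{\eps}$, whereas Landau's estimate for the class number only gives
\begin{equation}\label{eq:landau}
h_2(K)\leq h(K)\ll_{n,\eps}D_K^{\frac12+\eps}.
\end{equation}
Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTZ20} lowered the exponent to $0.2784\ldots$ for $n=3,4$, and to $\frac12-\frac1{2n}$ for $n\geq5$. In the latter range Bonolis \cite[Theorem 1.1]{Bon25} saved a further $\frac1{28n}-\frac3{28n(n-1)}$. We reprove his theorem in the following stronger form.

\begin{thm}\label{thm:main}
Let $n\geq5$ and $\tau_n=\frac12\log_2\frac{n-1}{n-2}$. For every number field $K$ of degree $n$ and every $\eps>0$,
\[
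h_2(K)\ll_{n,\eps}D_K^{\frac{1/2-1/n}{1-\tau_n}+\eps}.
\]
In particular, $h_2(K)\ll_{n,\eps}D_K^{\frac12-\frac1{2n}-\frac1{10n}+\eps}$.
\end{thm}

The proof in \cite{Bon25} combines two square sieves, the $q$-analogue of van der Corput's method, the Bombieri--Pila bound, an analysis of exceptional subspaces of $K$, and estimates for three-dimensional exponential sums that rely on Deligne's work. None of these is needed here, and we make no case distinction on the shape of the lattice $\OO_K$. Our inputs are classical: Minkowski's theorems, $2$-descent, and N\'eron's decomposition of the canonical height into local terms.

\section{Outline of the proof}
From now on implied constants may depend on $n$ and $\eps$. As in \cite{BSTTZ20}, each $2$-torsion class gives a small element of $\OO_K$ whose norm is a square up to sign. These elements lie in $O(D_K^{1/2-1/n})$ cosets $\beta+\Z$, so we must count integral points on that many curves $y^2=\pm N_{K/\Q}(x+\beta)$. We treat each curve separately.

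We fix some notation. Let $f\in\Z[x]$ have degree $n\geq5$, leading coefficient $\pm1$ and no repeated root. Let $\Delta$ be the absolute value of its discriminant, and let $H\geq2$ bound the absolute values of its coefficients. Denote by $C$ the smooth projective model of $y^2=f(x)$, by $J$ its Jacobian, and by $r$ the rank of $J(\Q)$. Put
\[
\PP=\{(x,y)\in\Z^2:\ y^2=f(x),\ y>0,\ |x|\leq H\}.
\]

\begin{thm}\label{thm:points}
We have $\#\PP\ll H^{\eps}\,2^{(\tau_n+\eps)r}$.
\end{thm}

For our curves, $2$-descent shows that $2^r\ll D_K^{\eps}h_2(K)$. Theorem \ref{thm:points} then leads to $h_2(K)\ll D_K^{1/2-1/n+\eps}h_2(K)^{\tau_n}$, which we solve for $h_2(K)$.

Theorem \ref{thm:points} follows by sphere packing from a gap principle. Let $P\mapsto P^*$ be the hyperelliptic involution. For $P,Q\in\PP$, let $\langle P,Q\rangle$ be the N\'eron--Tate inner product of the classes of $P-P^*$ and $Q-Q^*$ in the Euclidean space $J(\Q)\otimes\R\cong\R^r$.

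\begin{prop}\label{prop:gap}
The set $\PP$ can be partitioned into $O(H^{\eps})$ parts such that any two distinct points $P,Q$ of the same part satisfy
\[
(n-1)\langle P,Q\rangle<\langle P,P\rangle.
\]
\end{prop}

The inequality has no error term, so it applies to points of all canonical heights at once. We prove it in Section \ref{sec:local} by summing one local inequality over the places of $\Q$.

\section{Previous results}
Our strategy is the one that \cite[Section 5]{BSTTZ20} follows for cubic fields. There the bound for integral points in terms of the rank is that of Helfgott and Venkatesh \cite{HV06}, and the bound for the rank is that of Brumer and Kramer \cite{BK77}. We take from \cite{HV06} the idea of sorting points by their local behaviour and then packing spheres. The repulsion of points in the Mordell--Weil lattice goes back to Mumford \cite{Mum65}. The authors of \cite{BSTTZ20} suggest that their bound for integral points should have a hyperelliptic analogue, but for $n\geq5$ they count points by the Bombieri--Pila method.

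Repulsion in higher genus has been used by Ellenberg and Venkatesh \cite{EV05}, by Helfgott \cite{Hel07}, whose error term depends on the curve, and by Alp\"oge \cite{Alp18} in genus $2$. Yu, Yuan and Zhou \cite{YYZ26} bound all rational points on a curve of genus $g$ by $O_g(\min\{1+\frac5{4\sqrt g},1+\frac{3\log g}g\}^r)$. That bound is too large for our purpose, since to improve on \cite{BSTTZ20} one needs a base smaller than $2^{1/(n-1)}$. The new ingredient here is Proposition \ref{prop:gap}, which is uniform in $f$.

The table lists exponents of $D_K$ valid for all fields of degree $n$, rounded up.
\begin{center}
\begin{tabular}{|l|c|c|c|}
\hline
Source & $n=5$ & $n=6$ & $n=10$\\
\hline
\cite{BSTTZ20} & $0.400$ & $0.417$ & $0.450$\\
\cite{Bon25} & $0.399$ & $0.415$ & $0.448$\\
Theorem \ref{thm:main} & $0.379$ & $0.398$ & $0.438$\\
Corollary \ref{cor:KL} & $0.342$ & $0.364$ & $0.413$\\
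\hline
\end{tabular}
\end{center}

\subsection{A sharper exponent}
A deeper packing bound nearly doubles the saving of \cite{BSTTZ20} for large $n$. This is not needed for Theorem \ref{thm:main}. Let $\cos\vartheta=\frac1{n-1}$ with $0<\vartheta<\frac\pi2$, and put
\[
\mu=\frac{1-\sin\vartheta}{2\sin\vartheta},\qquad \tau_n'=(1+\mu)\log_2(1+\mu)-\mu\log_2\mu .
\]

\begin{cor}\label{cor:KL}
The first bound of Theorem \ref{thm:main} holds with $\tau_n'$ in place of $\tau_n$. The resulting exponent is $\frac12-\frac1n+O\bigl(\frac{\log n}{n^2}\bigr)$, with an absolute implied constant.
\end{cor}
\begin{proof}
Kabatiansky and Levenshtein \cite{KL78} proved that a set of unit vectors in $\R^r$ with mutual angles at least $\vartheta$ has $O(2^{(\tau_n'+\eps)r})$ elements. Use this instead of Lemma \ref{lem:rankin} in Section \ref{sec:proof}, and note that $\tau_n'<1$ and $\mu\asymp n^{-2}$.
\end{proof}

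\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Some lemmas}
Write $D=D_K$ and $B=D^{1/n}$. For $\beta\in K$, let $\|\beta\|$ be the largest absolute value of a conjugate of $\beta$. The first two lemmas are essentially in \cite{BSTTZ20}.

\begin{lem}\label{lem:lines}
Every $2$-torsion class contains an integral ideal $\mathfrak a$ such that $\mathfrak a^2=(\beta)$ with $\|\beta\|\leq B$. The elements of $\OO_K$ with $\|\beta\|\leq B$ lie in $O(D^{1/2-1/n})$ cosets of $\Z$.
\end{lem}
\begin{proof}
Let $\mathfrak b^2=(\gamma)$. Minkowski's theorem gives a nonzero $\xi\in\mathfrak b^{-1}$ with $|\sigma\xi|^2\leq B/|\sigma\gamma|$ for every embedding $\sigma$. Take $\mathfrak a=\xi\mathfrak b$ and $\beta=\xi^2\gamma$.

The lattice dual to $\OO_K$ is the inverse different. Its nonzero elements have norm at least $1/D$ in absolute value, and hence length $\gg1/B$. By transference, $\OO_K$ has a basis of vectors of length $O(B)$. It therefore has $O(B^n/D^{1/2})=O(D^{1/2})$ elements with $\|\beta\|\leq2B$. Each coset in question contains at least $B$ of them.
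\end{proof}

\begin{lem}\label{lem:subfield}
Only $O(D^{1/4+\eps})$ classes contain an ideal $\mathfrak a$ whose square is generated by an element of a proper subfield of $K$.
\end{lem}
\begin{proof}
There are $O(1)$ proper subfields $L$. Suppose that $\mathfrak a^2=(\beta)$ with $\beta\in L$, and write $\beta\OO_L=\mathfrak r\mathfrak c^2$ with $\mathfrak r$ integral and square-free. Every prime dividing $\mathfrak r$ ramifies in $K$, so there are $O(D^{\eps})$ choices for $\mathfrak r$. The class of $\mathfrak a$ is determined by $\mathfrak r$ and the class of $\mathfrak c$ in $L$. Since $D_L\leq D^{1/2}$, the claim follows from \eqref{eq:landau} for $L$.
\end{proof}

The next lemma is the standard bound from $2$-descent.

\begin{lem}\label{lem:rank}
If $f$ is irreducible and $K\cong\Q[x]/(f)$, then $2^r\ll\Delta^{\eps}h_2(K)$.
\end{lem}
\begin{proof}
Let $S$ consist of $\infty$ and the primes dividing $2\Delta$. Let $\Gamma$ be the Galois group of the maximal extension of $\Q$ unramified outside $S$. Since $J$ has good reduction outside $S$, the group $J(\Q)/2J(\Q)$ embeds in $H^1(\Gamma,J[2])$.

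Let $V\cong\F_2^n$ be the permutation module on the roots of $f$, and $V_0$ the submodule of vectors with sum zero. Then $J[2]$ is $V_0$ for odd $n$, and $V_0/\F_2$ for even $n$. The long exact sequences in cohomology give
\[
r\leq\dim H^1(\Gamma,V)+1+\dim H^2(\Gamma,\F_2).
\]
The last term is at most $\#S$, because $H^2(\Gamma,\F_2)$ embeds in $\bigoplus_{v\in S}\mathrm{Br}(\Q_v)[2]$; see \cite[Section 8.3]{NSW08}. By Shapiro's lemma and Kummer theory, $H^1(\Gamma,V)$ is the group of classes in $K^\times/K^{\times2}$ with even valuation at all primes not above $S$. The classes with even valuation everywhere form a subgroup of index at most $2^{n\#S}$ and of order $[\OO_K^\times:\OO_K^{\times2}]\,h_2(K)\leq2^nh_2(K)$. Thus $2^r\leq2^{O(\#S)}h_2(K)$, and $2^{O(\#S)}\ll\Delta^{\eps}$.
\end{proof}

We also need a weak form of Rankin's packing bound \cite{Ran55}.

\begin{lem}\label{lem:rankin}
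Let $0<\alpha<1$ and $r\geq1$. If $v_1,\ldots,v_N\in\R^r$ are unit vectors with $\langle v_i,v_j\rangle<\alpha$ for $i\neq j$, then $N\leq2r(r+1)\alpha^{-1/2}(1-\alpha)^{-r/2}$.
\end{lem}
\begin{proof}
Let $W_i$ be the set of nonzero $\xi$ in the unit ball with $\langle\xi,v_i\rangle\geq\sqrt\alpha\,|\xi|$. For fixed $\xi$, the vectors $v_i-\sqrt\alpha\,\xi/|\xi|$ with $\xi\in W_i$ have pairwise negative inner products. Hence $\xi$ lies in at most $r+1$ of the sets $W_i$. Each $W_i$ contains a cone of height $\sqrt\alpha$ over an $(r-1)$-dimensional ball of radius $\sqrt{1-\alpha}$. If $\omega_r$ denotes the volume of the unit ball in $\R^r$, it follows that
\[
N\cdot\tfrac1r\sqrt\alpha\,(1-\alpha)^{\frac{r-1}2}\omega_{r-1}\leq(r+1)\omega_r\leq2(r+1)\omega_{r-1}.\qedhere
\]
\end{proof}

\subsection{Sphere packing: proof of Theorem \ref{thm:points}}
Consider a part in Proposition \ref{prop:gap} with at least two points. For distinct $P,Q$ in it, we may apply the inequality in both orders, so
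\[
(n-1)\langle P,Q\rangle<\min\{\langle P,P\rangle,\langle Q,Q\rangle\}\leq\langle P,P\rangle^{1/2}\langle Q,Q\rangle^{1/2}.
\]
As the inequality is strict, both vectors are nonzero, and the cosine of their angle is less than $\alpha=\frac1{n-1}$. Since $(1-\alpha)^{-1/2}=2^{\tau_n}$, Lemma \ref{lem:rankin} shows that the part has $O(r^22^{\tau_nr})$ points. There are $O(H^{\eps})$ parts, and the theorem follows.\qed

\subsection{Conclusion}
Attach to each $2$-torsion class an element $\beta$ as in Lemma \ref{lem:lines}. It determines the class, and $N_{K/\Q}(\beta)=\pm(N\mathfrak a)^2$. By Lemma \ref{lem:subfield}, all but $O(D^{1/4+\eps})$ of these elements generate $K$.

Fix a coset of $\Z$ containing such a generator $\beta_0$. Every $\beta$ in this coset equals $\beta_0+x$ for an integer $|x|\leq2B$, and so gives a point $(x,N\mathfrak a)$ on one of the two curves
\[
y^2=f(x),\qquad f(x)=\pm N_{K/\Q}(x+\beta_0).
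\]
Here $f$ is irreducible, $\Q[x]/(f)\cong K$, and we may take $H\ll D$. By Theorem \ref{thm:points}, Lemma \ref{lem:rank} and \eqref{eq:landau}, the coset contains $O(D^{\eps}h_2(K)^{\tau_n})$ of our elements. Summing over the cosets gives
\[
h_2(K)\ll D^{\frac14+\eps}+D^{\frac12-\frac1n+\eps}h_2(K)^{\tau_n}.
\]
Since $0<\tau_n<1$ and $\frac12-\frac1n>\frac14$, this proves the first bound of Theorem \ref{thm:main}.

For the second we need $\frac{1/2-1/n}{1-\tau_n}\leq\frac12-\frac3{5n}$. With $m=n-2\geq3$, this is equivalent to $(m+\frac45)\log(1+\frac1m)\leq\frac85\log2=1.109\ldots$. From $\log(1+t)\leq t-\frac{t^2}2+\frac{t^3}3$ we see that the left side is at most $1+\frac3{10m}+\frac{4-m}{15m^3}<1.103$.\qed

\section{The relevant local heights}\label{sec:local}
It remains to prove Proposition \ref{prop:gap}. Throughout, $P=(x,y)$ and $Q=(x',y')$. The absolute values $|\cdot|_v$ on $\Q$ satisfy the product formula and are extended to $\overline\Q_v$.

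\subsection{N\'eron's pairing}
We use the following classical facts; see \cite{Ner65} and \cite[Sections 2--4]{Gro86}. Let $v$ be a place of $\Q$ and $E$ a finite extension of $\Q_v$. To divisors $\mathsf a,\mathsf b$ of degree zero on $C_E$ with disjoint supports, N\'eron attaches a real number $[\mathsf a,\mathsf b]_v$, which does not change when $E$ is enlarged.
\begin{itemize}
\item[$i)$] The pairing is symmetric, biadditive and continuous in the points of the supports. Moreover, $[\dv\phi,\mathsf b]_v=\log|\phi(\mathsf b)|_v$.
\item[$ii)$] For divisors over $\Q$, the sum $\sum_v[\mathsf a,\mathsf b]_v$ has finitely many nonzero terms and equals the N\'eron--Tate inner product of their classes.
\item[$iii)$] If $v=\infty$, then $[\mathsf a,\mathsf b]_v=G(\mathsf b)$. Here $G$ is harmonic on $C(\C)$ outside the support of $\mathsf a$, and $G-\ord_R(\mathsf a)\log|z|$ is harmonic near each point $R$ with local coordinate $z$.
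\item[$iv)$] Let $v$ be finite, $\varpi$ a uniformizer of $E$, and $\mathcal C$ a regular proper model of $C$ over $\OO_E$. Identify divisors with their closures in $\mathcal C$. There is a rational combination $\Phi$ of components of the special fibre such that $\mathsf a+\Phi$ has intersection number zero with every component. For any such $\Phi$ we have $\Phi^2\leq0$ and $[\mathsf a,\mathsf b]_v=\bigl((\mathsf a+\Phi)\cdot\mathsf b\bigr)\log|\varpi|_v$.
\end{itemize}
For $P\in\PP$ and $Q\neq P,P^*$, define
\[
\lambda_v(P,Q)=-\tfrac12[P-P^*,Q-Q^*]_v,\qquad
\lambda_v(P)=\lim_{Q\to P}\bigl(\lambda_v(P,Q)+\log|x-x'|_v\bigr),
\]
where the limit is taken in $C(\Q_v)$. Then, for distinct $P,Q\in\PP$,
\begin{equation}\label{eq:sum}
\langle P,Q\rangle=-2\sum_v\lambda_v(P,Q),\qquad \langle P,P\rangle=-2\sum_v\lambda_v(P).
\end{equation}
The first formula is $ii)$. For the second, choose $\phi\in\Q(C)$ with a simple zero at $P$ and a simple pole at $P^*$. As $Q\to P$ we have $\phi(Q)/\phi(Q^*)\sim b\,(x-x')^2$, with $b\in\Q^\times$ independent of $v$. By $i)$ the limit exists, and $-2\lambda_v(P)=[P-P^*-\dv\phi,\,P-P^*]_v+\log|b|_v$. Now sum over $v$.

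\subsection{Proof of Proposition \ref{prop:gap}}
We deduce the proposition from the following local statement.

\begin{lem}\label{lem:local}
For each place $v$ there is a partition of $\PP$ with the following property. For distinct $P,Q$ in the same part, there exist $c\geq0$ and $\rho>0$ such that
\begin{align}
\lambda_v(P)&\leq c+\log|f(x)|_v-(n-1)\log\rho,\label{eq:a}\\
\lambda_v(P,Q)&\geq c+\log|x-x'|_v-\log\rho,\label{eq:b}
\end{align}
and \eqref{eq:b} is strict if $v=\infty$. The number of parts is $O(\log H)$ for $v\in\{2,\infty\}$, it is $O(\ord_p\Delta)$ for odd $p\mid\Delta$, and it is $1$ for all other places.
\end{lem}

Take the common refinement of these partitions. Since $\Delta\ll H^{2n-2}$, the divisor bound shows that it has $O(H^{\eps})$ parts. For distinct $P,Q$ in one part, subtract $n-1$ times \eqref{eq:b} from \eqref{eq:a}. The terms in $\rho$ cancel and $(2-n)c\leq0$, so
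\[
\lambda_v(P)-(n-1)\lambda_v(P,Q)\leq\log|f(x)|_v-(n-1)\log|x-x'|_v,
\]
with strict inequality at $\infty$. The right side sums to zero over all $v$ by the product formula. Proposition \ref{prop:gap} now follows from \eqref{eq:sum}.\qed

\subsection{Proof of Lemma \ref{lem:local}: the infinite place}
Let $d$ be the distance from $x$ to the nearest complex root of $f$. The $O(1)$ points with $d\leq1$ each form a part. Every other point has $2^k<d\leq2^{k+1}$ for some $0\leq k\ll\log H$. For given $k$, these $x$ lie in $n$ intervals of length $2^{k+2}$, which we cut into pieces of length $2^{k-6}$. This produces $O(\log H)$ parts.

Let $P,Q$ be distinct points of one part, and put $\rho=d/2$. Then $|x-x'|\leq\rho/32$ and $|f(x)|\geq\rho^n$. The disc $|t-x|\leq\rho$ contains no root of $f$, so its preimage in $C(\C)$ consists of two copies of it. Since $y,y'>0$, the points $P$ and $Q$ lie on the same copy, on which we use $t$ as a coordinate.

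By $iii)$, the function $u=\lambda_\infty(P,\cdot)$ is harmonic away from $P$ and $P^*$, and it changes sign under the involution. Moreover,
\[
w(t)=u(t)+\log\frac{|t-x|}\rho
\]
is harmonic on the whole disc. Let $c$ be the maximum of $|u|$ on the circle $|t-x|=\rho/2$, attained at $t_0$. Apply the maximum principle to $C(\C)$ with the two discs above $|t-x|<\rho/2$ removed. It gives $|u|\leq c$ on the circle $|t-x|=\rho$. There $w=u$, so $|w|\leq c$ on the whole disc. In particular $\lambda_\infty(P)=w(x)+\log\rho\leq c+\log\rho$, which implies \eqref{eq:a}.

Next, $w(t_0)=\pm c-\log2$, and the minus sign is impossible because $w\geq-c$. So the nonnegative harmonic function $c-w$ equals $\log2$ at $t_0$. By Harnack's inequality it is at most $9\log2$ on $|t-x|\leq\rho/2$. Writing $\ell=\log(\rho/|x-x'|)\geq5\log2$, we obtain
\[
\lambda_\infty(P,Q)=w(x')+\ell\geq c-9\log2+\ell>c-\ell .
\]
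This is the strict form of \eqref{eq:b}.

\subsection{Proof of Lemma \ref{lem:local}: the finite places}
Fix a prime $p$ and write $|\cdot|=|\cdot|_p$. By a \emph{chart} we mean a substitution
\[
x=a+\pi X,\qquad y=\kappa(2Y+e),\qquad e\in\{0,1\},\quad |\kappa|^2\geq|\pi|^n>0,
\]
defined over a finite extension $E$ of $\Q_p$, which turns $y^2=f(x)$ into $Y^2+eY=F(X)$ with $F\in\OO_E[X]$. The reduction of this affine curve has at most two irreducible components. We call a point \emph{smooth} in the chart if it is integral and reduces to a smooth point, that is, if $X,Y\in\OO_E$ and $\max\{|2Y+e|,|F'(X)|\}=1$.

\begin{lem}\label{lem:chart}
Suppose that distinct $P,Q\in\PP$ are smooth in a chart and reduce to the same component. Then \eqref{eq:a} and \eqref{eq:b} hold with $\rho=|\pi|$ and some $c\geq0$.
\end{lem}
\begin{proof}
Resolution of singularities for arithmetic surfaces does not alter the regular locus \cite[Section 8.3.4]{Liu02}. Hence the smooth locus of $Y^2+eY=F(X)$ over $\OO_E$ is an open subscheme of a regular proper model $\mathcal C$. The sections $P$ and $Q$ meet the same component of the special fibre, and so do $P^*$ and $Q^*$. One $\Phi$ in $iv)$ therefore serves for both $P-P^*$ and $Q-Q^*$, and $\Phi\cdot(Q-Q^*)=-\Phi^2$.

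Let $(X,Y)$ and $(X',Y')$ be the coordinates of $P$ and $Q$. The intersection number of these sections is given by
\[
|\varpi|^{P\cdot Q}=\max\{|X-X'|,|Y-Y'|\}=:\delta(P,Q).
\]
The same holds with $P^*$ or $Q^*$ in place of $P$ or $Q$, where the involution is $Y\mapsto-Y-e$. So $iv)$ becomes
\begin{equation}\label{eq:formula}
\lambda_p(P,Q)=c+\log\frac{\delta(P,Q^*)}{\delta(P,Q)},\qquad c=\tfrac12\Phi^2\log|\varpi|\geq0 .
\end{equation}
Since $\delta(P,Q)\leq1$ and $\delta(P,Q^*)\geq|X-X'|=|x-x'|/\rho$, we obtain \eqref{eq:b}.

Formula \eqref{eq:formula} also holds, with the same $c$, for all $Q\in C(\Q_p)$ near $P$. As $Q\to P$ we have $\delta(P,Q^*)\to|2Y+e|$, and by smoothness
\[
\frac{\delta(P,Q)}{|X-X'|}\to\max\Bigl\{1,\frac{|F'(X)|}{|2Y+e|}\Bigr\}=\frac1{|2Y+e|}.
\]
Hence $\lambda_p(P)=c+\log\rho+\log|2Y+e|^2$. Now \eqref{eq:a} follows from $|2Y+e|^2=|f(x)|/|\kappa|^2\leq|f(x)|\rho^{-n}$.
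\end{proof}

To finish, we assign to each point of $\PP$ a chart in which it is smooth, and partition $\PP$ by chart and component. Below, $\theta$ runs over the roots of $f$ in $\overline\Q_p$, all of which are integral.

\smallskip
\emph{Odd $p$.} Let $\rho$ be the second smallest of the $n$ numbers $|x-\theta|$, counted with multiplicity. Attach to $P$ the disc $|t-x|\leq\rho$. For each disc that occurs, choose a root $a$ in it, and choose $\pi,\kappa\in\overline\Q_p$ with
\[
|\pi|=\rho,\qquad|\kappa|^2=\prod_\theta\max\{|a-\theta|,\rho\}\geq\rho^n .
\]
Take $e=0$ and $F(X)=f(a+\pi X)/4\kappa^2$. Then $F$ has integral coefficients and nonzero reduction. The roots of this reduction, with multiplicity, are the residues of $(\theta-a)/\pi$ for $\theta$ in the disc. At most one $\theta$ satisfies $|x-\theta|<\rho$. So the residue of $(x-a)/\pi$ is not a multiple root, and $P$ is smooth in this chart.

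The disc contains two roots, so $|\Delta|\leq\rho\leq1$. If $p\nmid\Delta$, the only disc is therefore the unit disc. The reduction of $F$ is then square-free of degree $n$, so there is one component and one part. If $p\mid\Delta$, note that the disc is determined by $a$ and $\rho$, and that $\rho^{n!}$ is an integral power of $p$. This gives $O(\ord_p\Delta)$ parts.

\smallskip
\emph{The prime $p=2$.} Let $k\geq0$ be the least integer such that $|x-\theta|\geq2^{-k}$ for all $\theta$. Since $|x-\theta|\geq|f(x)|\gg H^{-n-1}$, we have $k\ll\log H$. Put $\pi=2^{k+2}$. If $k\geq1$, some root satisfies $|x-\theta|<2^{1-k}$, and this root determines $x$ modulo $2^k$. So for each $k$, the integers $x$ lie in at most $4n$ classes modulo $\pi$.

For each $k$ and each such class, choose one point $(a,\kappa)\in\PP$ belonging to them. Then $|\kappa|^2=|f(a)|\geq2^{-kn}\geq|\pi|^n$, and
\[
f(a+\pi X)=\kappa^2\prod_\theta\Bigl(1+\frac{\pi X}{a-\theta}\Bigr)=\kappa^2\bigl(1+4F(X)\bigr),\qquad F\in\Z_2[X].
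\]
This is a chart with $e=1$. The points of the class are integral in it, and they are smooth because $|2Y+1|=1$. We obtain $O(\log H)$ parts. This completes the proof of Lemma \ref{lem:local}, and with it that of Theorem \ref{thm:main}.\qed

\end{document}
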